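\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\td}{td}

\title[Relative Manin--Mumford in positive characteristic]{A relative Manin--Mumford theorem for polynomials in positive characteristic}
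\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when finitely many marked points, for families of polynomials over a base of any dimension in characteristic $p$, are simultaneously preperiodic on a Zariski dense set of parameters, provided that none of the degrees is a power of $p$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

In 2011, Baker and DeMarco \cite{BD11} proved that two complex numbers $a$ and $b$ are both preperiodic for $x^d+\lambda$ for infinitely many $\lambda$ only if $a^d=b^d$. This is a dynamical counterpart of a theorem of Masser and Zannier \cite{MZ} on torsion points in families of elliptic curves. Baker and DeMarco \cite{BD13} went on to conjecture that $N+1$ marked points in an $N$-dimensional family of complex rational maps are simultaneously preperiodic on a Zariski dense set only if they are dynamically related, and DeMarco and Mavraki \cite{DM} formulated a general relative Manin--Mumford conjecture. In characteristic $p$ the answer must take a different form, since every element of $\Fpbar$ is preperiodic for every polynomial over $\Fpbar$. Ghioca \cite{Gh} took up the problem in this setting and solved it for $x^d+\lambda$ and two constant points. In this paper we solve it for any number of marked points, over a base of any dimension, for all families of polynomials whose degrees are not powers of $p$.

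A \emph{pair} $(f,a)$ over a field $F$ consists of a polynomial $f\in F[x]$ of degree at least $2$ and a point $a\in F$. Two pairs $(f,a)$ and $(g,b)$ are \emph{related} if there are a pair $(h,c)$ and nonconstant polynomials $A_1,A_2$ over $\Fbar$, and integers $m,n\ge1$ and $i,j\ge0$, such that
\begin{equation}\label{related}
f^m\circ A_1=A_1\circ h,\quad g^n\circ A_2=A_2\circ h,\quad f^i(a)=A_1(c),\quad g^j(b)=A_2(c).
\end{equation}
A pair is \emph{normalized} if $f$ is monic and $f(0)=0$. Every pair can be normalized by an affine conjugation over $\Fbar$. Given normalized pairs $(f_i,a_i)_{i\in I}$ in characteristic $p$ and a subset $J\subseteq I$, let $F_J$ be the field generated over $\Fp$ by the points $a_i$ and the roots of the $f_i$, for $i\in J$. Its algebraic closure does not depend on the normalizations.

\begin{definition}
Let $k$ be an algebraically closed subfield of $F$, and let $\td_k(J)$ be the transcendence degree of $kF_J$ over $k$. The set $J$ is \emph{free over $k$} if
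\begin{enumerate}
\item[(a)] no $a_i$ with $i\in J$ is preperiodic for $f_i$;
\item[(b)] no two of the pairs indexed by $J$ are related; and
\item[(c)] $\td_k(J')\ge |J'|$ for every $J'\subseteq J$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main}
Let $\Omega$ be an algebraically closed field of characteristic $p$, let $V$ be an irreducible variety over $\Omega$, and let $(f_i,a_i)_{i\in I}$ be finitely many pairs over $\Omega(V)$ whose degrees are not powers of $p$. Then the set
$$\{\lambda\in V(\Omega)\colon a_i(\lambda)\text{ is preperiodic for }f_{i,\lambda}\text{ for all }i\in I\}$$
is Zariski dense in $V$ if and only if every subset of $I$ which is free over $\Fpbar$ is also free over $\Omega$.
\end{theorem}

Here $\lambda$ ranges over an open set on which the pairs specialize with their degrees unchanged. If $|I|>\dim V$, the theorem says that density forces one of the $a_i$ to be preperiodic, or two of the pairs to be related, or some $m$ of the pairs to be defined over a field of transcendence degree less than $m$ over $\Fp$. Applying our method to fiber powers, as in \cite{DGH}, we also obtain a uniform statement.

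\begin{corollary}\label{uniform}
For each prime $p$ and each integer $e$ there is a constant $C$ with the following property. Let $f$ and $g$ be polynomials over an algebraically closed field of characteristic $p$, whose degrees lie between $2$ and $e$ and are not powers of $p$. Let $Z\subset\bA^2$ be an irreducible curve of degree at most $e$, neither horizontal nor vertical, which contains more than $C$ preperiodic points of $(f,g)$. Then either $Z$ is preperiodic for $(f^m,g^n)$ for some $m,n\ge1$, or $f$, $g$ and $Z$ are defined over $\Fpbar$ after an affine change of each coordinate.
\end{corollary}

We do not treat degrees which are powers of $p$, and Theorem~\ref{main} is false for them. Indeed, take $\theta\in\Omega\setminus\Fpbar$, the polynomial $x^p+\theta x$, and the points $\lambda$, $\mu$ and $\lambda+\mu$ on $V=\bA^2$. These three pairs form a set which is free over $\Fpbar$ (see Subsection~\ref{sub:pairs}) but not over $\Omega$. Yet the third point is preperiodic whenever the first two are.

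To each pair we attach a nef divisor on the tower of all models of its field of definition. This is a geometric adelic divisor in the sense of Yuan and Zhang \cite{YZ2}, and our use of the Hodge index theorem follows \cite{BFJ,YZ1}. The main point is that the divisors of a free set have positive intersection number. For two pairs we compare the two orbits near infinity, as is done with B\"ottcher coordinates in \cite{BD11,BD13,FG}. Complex analysis is replaced by the fact that the coefficients of our divisors have unbounded denominators prime to $p$. An argument of Runge type plays the role of the algebraization theorem of Xie used in \cite{FG}. For more than two pairs we restrict to the hypersurfaces on which one point is preperiodic. The difficulty is that two other pairs might become related on each of these hypersurfaces, with no bound on the complexity of the relation; Proposition~\ref{prop:three} rules this out.

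In characteristic $0$, one-parameter families of polynomials were studied in \cite{GHT,BD13} and treated in general by Favre and Gauthier \cite{FG}. For bases of higher dimension see \cite{GHN} and the recent works \cite{DM2,GY,DAO}; Ji and Yap \cite{JY} proved a uniform Manin--Mumford theorem for split maps over $\mathbb C$. In characteristic $p$, the theorem of \cite{Gh} was extended to other special one-parameter families by Ghioca and Hsia and by Lee and Nam (see \cite{LN1,LN2} and the references there). Asgarli and Ghioca \cite{AG} point to the lack of a result for general families as the main obstacle to their conjecture on colliding orbits.

Section~\ref{notation} contains the definitions and the standard facts which we use. In Section~\ref{proof} we prove the positivity statement, Proposition~\ref{prop:main}, and deduce Theorem~\ref{main} and Corollary~\ref{uniform} from it.

\section{Notation}\label{notation}

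Let $k$ be an algebraically closed field of characteristic $p$, and let $F$ be a finitely generated extension of $k$ of transcendence degree $n$. From now on, pairs over $F$ are normalized, the roots of their polynomials lie in $F$, and their degrees are not powers of $p$.

\subsection{Divisors on models}
A \emph{model} is a normal projective variety over $k$ with function field $F$. Let $\cV$ be the set of valuations $\ord_E$, where $E$ is a prime divisor on some model. A \emph{b-divisor} is a function $D\colon\cV\to\mathbb R$ which is nonzero on only finitely many prime divisors of each model $B$. We write $D(E)$ for $D(\ord_E)$, and $D_B=\sum_{E\subset B}D(E)E$. Inequalities, maxima and minima of b-divisors are taken pointwise.

A $\bQ$-Cartier divisor on $B$ defines a b-divisor by pullback. Such a b-divisor is called \emph{Cartier} and is said to be \emph{determined} on $B$; it is nef or big if the divisor on $B$ is. For $u\in F^\times$ we have the Cartier b-divisors $\dv u\colon w\mapsto w(u)$ and $\log|u|=-\dv u$, and we put $\log|0|=-\infty$. The b-divisor $\max(0,\log|u_1|,\dots,\log|u_l|)$ is the pullback of a hyperplane under $(1:u_1:\dots:u_l)$, so it is Cartier and nef. We write $(u)_\infty=\max(0,\log|u|)$.

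Maxima and minima of Cartier b-divisors are Cartier. If two of them have minimum $0$, their supports are disjoint on every model which determines both.

\subsection{The divisor of a pair}\label{sub:pairs}
Let $(f,a)$ be a pair, with $f=\prod_{i=1}^d(x-x_i)$, and put
$$a_m=f^m(a),\qquad M=\max(0,\log|x_1|,\dots,\log|x_d|),\qquad N_m=\max(M,\log|a_m|).$$
At a valuation $w$ where $\log|x|\le M$ we have $\log|f(x)|\le dM$. At a valuation where $\log|x|>M$ we have, for all $l\ge1$,
\begin{equation}\label{escape}
f^l(x)=x^{d^l}(1+\varepsilon),\qquad w(\varepsilon)\ge -w(x)-M(w)>0.
\end{equation}
Hence $d^{-m}N_m$ decreases to a b-divisor $D\ge0$, whose value at $w$ is the local canonical height of $a$. Moreover,
\begin{equation}\label{approx}
N_m-M\le d^mD\le N_m,
\end{equation}
and $d^mD=\log|a_m|$ wherever either side exceeds $M$. So $D$ takes rational values, and $D=0$ if $a$ is preperiodic. When several pairs are present we add subscripts, as in $M_a$ and $D_a$, or $M_i$, $N_{i,m}$ and $D_i$.

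Benedetto \cite{Ben} proved that, for a polynomial over a function field of one variable which is not conjugate to one with constant coefficients, every point of canonical height zero is preperiodic. If $f$ is conjugate to a polynomial over $k$, then $M=0$ and $D=(a)_\infty$. Thus, when $n=1$, a pair which is free over $k$ has $D\ne0$.

By the Nullstellensatz, being related is unaffected by extending $F$. In \eqref{related}, the curve parametrized by $(A_1,A_2)$ contains infinitely many preperiodic points of $(f,g)$. So if two pairs are related, then $a$ and $b$ are algebraically dependent over the field generated by the coefficients of $f$ and $g$. Also, $\deg f$ and $\deg g$ have a common power, and $D_a$ is a positive multiple of $D_b$.

\subsection{Intersection numbers}
We define the intersection number of $n$ b-divisors, each of which is Cartier or the divisor of a pair, by replacing each $D$ with $d^{-m}N_m$ and letting $m\to\infty$. The limit exists by \eqref{approx}, and we extend it multilinearly. We count the divisors of pairs as nef.

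Two standard facts pass to the limit. First, a product of $n-1$ nef factors and one nonnegative factor is nonnegative. Second, if $R$ is a product of $n-2$ nef factors, then the form $(\psi,\psi')\mapsto\psi\cdot\psi'\cdot R$ has at most one positive eigenvalue (the Hodge index theorem). For such $R$ we have
\begin{equation}\label{square}
(u)_\infty^2\cdot R=0\qquad\text{and}\qquad D^2\cdot R=0.
\end{equation}
The second equality holds because $N_m\le M+(a_m)_\infty$ and $(a_m)_\infty\le d^mN_0$, so that $N_m^2\cdot R=O(d^m)$.

The letter $H$ denotes an ample divisor on a model. Whether a product of nef factors with a power of $H$ is positive does not change if $H$ is replaced by another nef and big Cartier b-divisor.

\subsection{Changing the field}\label{sub:change}
We use three operations.

\emph{Restriction.} If $a$ and the $x_i$ are regular at the generic point of a subvariety $Y$ of a model, we obtain a pair over $k(Y)$, whose divisor we denote by $D|_Y$. Its b-divisors $M$ and $N_m$ are the restrictions of the original ones to the strict transform of $Y$.

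\emph{Generic fibers.} Let $u_1,\dots,u_j\in F$ be algebraically independent over $k$, and let $k'$ be the algebraic closure of $k(u_1,\dots,u_j)$. A product $R$ of $n-j$ nef factors is positive when computed for $k'F/k'$ if and only if $R\cdot(u_1)_\infty\cdots(u_j)_\infty>0$.

\emph{Generic sections.} Let $H$ be very ample on $B$, and let $1\le j\le n$. Intersect $B$ with $n-j$ generic members of $|H|$, over the algebraic closure $k'$ of the field generated by their coefficients. By Bertini's theorem we get a variety of dimension $j$ over $k'$, and its function field contains $F$. A product $R$ of $j$ factors computed on it equals $R\cdot H^{n-j}$. Also $\td_{k'}(J)=\min(\td_k(J),j)$, so free sets with at most $j$ elements remain free. If $j=2$, distinct prime divisors $Y$ of $B$ give distinct curves, whose function fields contain $k(Y)$.

\subsection{Surfaces}
When $n=2$ we use only smooth models. A \emph{nef class} is a system $\alpha=(\alpha_B)$ of nef real numerical classes which is compatible with pushforward. We call any b-divisor nef if its class is nef. For nef classes the numbers $\alpha_B\cdot\beta_B$ decrease under blowing up, and we let $\alpha\cdot\beta$ be their infimum. For $\psi$ determined on $B$ we put $\alpha\cdot\psi=\alpha_B\cdot\psi_B$. By \eqref{approx}, these definitions agree with the previous one. Since exceptional curves have negative definite intersection matrix, a b-divisor whose class is zero is the pullback of an $\mathbb R$-divisor on a model.

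For a curve $Y$ and a Cartier b-divisor $\psi$, we write $\psi\cdot Y$ for the degree of $\psi$ on the strict transform of $Y$. If $z$ is a closed point of a model and $\fa$ is an $\fm_z$-primary ideal, then $\dv\fa$ is the Cartier b-divisor equal to $w(\fa)$ at the valuations $w$ centered at $z$ and to $0$ elsewhere. Its self-intersection is $-e(\fa)$, where $e(\fa)$ is the Hilbert--Samuel multiplicity.

\section{Proofs of the main results}\label{proof}

We begin with three lemmas which hold in any dimension.

\begin{lemma}\label{lem:big}
Let $L$ be a finite sum of divisors of pairs and of b-divisors $(u)_\infty$, with $L^n>0$, and let $H$ be ample on $B$. Then $L\ge\epsilon H+t\dv\varphi$ for some rational $\epsilon,t>0$ and some $\varphi\in F^\times$. Furthermore, there is a dense open set $U\subseteq B$ such that $(L|_Y)^{\dim Y}>0$ for every subvariety $Y$ of positive dimension which meets $U$.
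\end{lemma}

\begin{proof}
Let $L_m$ be obtained from $L$ by replacing each $D_i$ with $d_i^{-m}N_{i,m}$. Then $L_m^n\ge L^n$ and $L_m^{n-1}\cdot H\le L_0^{n-1}\cdot H$. Siu's criterion \cite[Theorem~2.2.15]{Laz}, valid in any characteristic, says that $P-Q$ is big if $P$ and $Q$ are nef and $P^n>nP^{n-1}\cdot Q$. So $L_m-2\epsilon H$ is big for some $\epsilon>0$ independent of $m$. For large $m$ the divisor $\epsilon H-\sum d_i^{-m}M_i$ is also big, and hence
$$L_m-\sum d_i^{-m}M_i\ge\epsilon H+t\dv\varphi$$
for suitable $t$ and $\varphi$. The left side is at most $L$ by \eqref{approx}. Being an inequality between Cartier b-divisors, it restricts to every $Y$ meeting a suitable open set. There it gives $(L|_Y)^{\dim Y}\ge(\epsilon H|_Y)^{\dim Y}>0$.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $D\neq0$, then $a$ is preperiodic on infinitely many prime divisors of any model.
\end{lemma}

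\begin{proof}
Let $y\in F^\times$ be preperiodic: we take a nonzero root of $f$, or $y=1$ if $f=x^d$. If the lemma fails, then $X_m=a_m/y$ and $X_m-1$ are units on an open set independent of $m$. Pass to a generic section of dimension one, on which $\deg D>0$. There $\deg X_m=d^m\deg D+O(1)$.

For large $m$, write $X_m=W_m^{p^j}$ with $W_m$ separating. Since $W_m^{-1}\{0,1,\infty\}$ lies in a fixed finite set, the Riemann--Hurwitz formula bounds $\deg W_m$. So for some $l\ge1$ there are infinitely many $m$ with $\deg W_{m+l}=\deg W_m$. For these $m$ the ratio $\deg X_{m+l}/\deg X_m$ is a power of $p$. It tends to $d^l$, which is not a power of $p$, a contradiction.
\end{proof}

The next lemma is a form of the integration formula of Chambert-Loir and Thuillier \cite{CLT}.

\begin{lemma}\label{lem:restrict}
Let $Y$ be a prime divisor to which $n-1$ given pairs restrict. Then
$$D_1|_Y\cdots D_{n-1}|_Y=\inf_\psi\ \psi\cdot D_1\cdots D_{n-1},$$
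where $\psi$ runs through the Cartier b-divisors with $\psi\ge0$ and $\psi(Y)\ge1$.
\end{lemma}

\begin{proof}
The left side is at most the right side because the $N_{i,m}$ are nef. For the converse, let $G=(1/u)_\infty$, where $\ord_Yu=1$, and let $B$ be a model which contains $Y$ and determines $G$ and the $N_{i,0}$. Choose an ample divisor $\Delta\ge\max_iN_{i,0}$ on $B$ which does not contain $Y$ but contains all other components of $G_B$. For $T\in\mathbb N$ put $\psi_T=\max(G-T\Delta,0)$.

Fix $m$. The $N_{i,m}$ are determined on a model which is isomorphic to $B$ outside $\Supp\Delta$. For large $T$ the trace of $\psi_T$ on that model is $Y$, and so
\begin{equation}\label{trace}
\psi_T\cdot\prod_i d_i^{-m}N_{i,m}=\prod_id_i^{-m}N_{i,m}|_Y.
\end{equation}

Let $l>m$ and $\delta=d_i^{-m}N_{i,m}-d_i^{-l}N_{i,l}$, so that $0\le\delta\le2^{-m}\Delta$. Let $R$ be a product of $n-2$ nef Cartier b-divisors, each at most $\Delta$, and let $E$ be a prime divisor on a model which determines everything. If $\psi_T(E)=0$, then $\psi_T\cdot E\cdot R\ge0$. Otherwise $\psi_T-(G-T\Delta)$ is effective and does not contain $E$, so $\psi_T\cdot E\cdot R\ge-T\Delta\cdot E\cdot R$; in this case also $T\delta(E)\le2^{-m}G(E)$. Multiplying by $\delta(E)$ and summing, we get
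$$\psi_T\cdot\delta\cdot R\ge-2^{-m}\,G\cdot\Delta\cdot R\ge-2^{-m}\,G\cdot\Delta^{n-1}.$$
So replacing $m$ by $l$ on the left of \eqref{trace}, one factor at a time, increases it by at most $2^{-m}(n-1)G\cdot\Delta^{n-1}$. We let $l\to\infty$ and then $m\to\infty$.
\end{proof}

In the next four lemmas, $n=2$.

\begin{lemma}\label{lem:hodge}
Two nonzero nef classes $\alpha$ and $\beta$ with $\alpha\cdot\beta=0$ are proportional.
\end{lemma}

\begin{proof}
Take $H$ on a model where both classes are nonzero, scale so that $\alpha\cdot H=\beta\cdot H$, and put $\nu=\alpha-\beta$. For higher models $B'\to B$ we have $\nu_B^2\ge\nu_{B'}^2\ge-2\alpha_{B'}\cdot\beta_{B'}$. Hence $\nu_B^2\ge0$, and $\nu_B=0$ by the Hodge index theorem.
\end{proof}

\begin{lemma}\label{lem:equi}
Assume $D\ne0$, and let $Y_1,Y_2,\dots$ be distinct curves on a model, on each of which $a$ is preperiodic. Then for every Cartier b-divisor $\psi$,
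$$\lim_{j\to\infty}\frac{\psi\cdot Y_j}{H\cdot Y_j}=\frac{\psi\cdot D}{H\cdot D}.$$
The same holds when $\psi$ is the divisor of a pair, with $\psi\cdot Y_j=\deg(\psi|_{Y_j})$.
\end{lemma}

\begin{proof}
On each model the classes $Y_j/(H\cdot Y_j)$ are bounded. Their limit along any nonprincipal ultrafilter is a nef class $\alpha$, because the $Y_j$ are distinct. On $Y_j$ we have $N_m=M$, so $\alpha\cdot D\le d^{-m}\alpha\cdot M$ for all $m$. By Lemma~\ref{lem:hodge}, $\alpha$ is the class of $D/(H\cdot D)$. The last assertion follows from \eqref{approx}.
\end{proof}

\begin{lemma}\label{lem:rigid}
Assume that the divisor $D$ of a pair is not Cartier. Then every nef b-divisor $D'\ge0$ with rational values and $D\cdot D'=0$ is a rational multiple of $D$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:hodge}, the class of $\nu=cD-D'$ is zero for some rational $c\ge0$, and so $\nu$ is Cartier. Suppose $\nu\ne0$. Then $\nu^+=\max(\nu,0)$ and $\max(-\nu,0)$ are nonzero and numerically equivalent, and they have disjoint supports on a suitable model. Hence $\nu^+$ is nef. Since $\nu^+\le cD$, we have $D\cdot\nu^+=0$ by \eqref{square}. So $D$ has the class of a rational multiple of $\nu^+$. This makes $D$ Cartier, a contradiction.
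\end{proof}

The following lemma supplies the denominators prime to $p$. Let $z$ be a point of a smooth curve $E$ on a model, and take local coordinates $\xi,\xi'$ at $z$ with $E=\{\xi=0\}$. We write $w_j\in\cV$ for the monomial valuation with $w_j(\xi)=j$ and $w_j(\xi')=1$.

\begin{lemma}\label{lem:special}
Let $\psi$ and $\Delta$ be Cartier, with $0\le\psi\le M$, $\Delta\ge0$ and $D\cdot\psi>0$. Let $\Sigma$ be a finite set of Cartier b-divisors containing $\psi$, $\Delta$, $M$ and $N_0$. There is a constant $C$ such that for each large $m$ we can find a model $B'$, a smooth curve $E\subset B'$ and a point $z\in E$ for which:
\begin{enumerate}
\item[(i)] $\psi(E)>0$, $\Delta(E)\le C\psi(E)$ and $D(E)=d^{-m}M(E)$;
\item[(ii)] each member of $\Sigma$ is determined on $B'$, and is a multiple of $E$ near $z$;
\item[(iii)] $D(w_j)=jD(E)+\sigma/d^{m+1}$ for all large $j$, where $\sigma$ is a nonzero integer whose prime-to-$p$ part has absolute value at most $3d$.
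\end{enumerate}
In particular, if $D\cdot M>0$, then $D$ is not Cartier, and its values have unbounded $\ell$-adic denominators for each prime $\ell\neq p$ dividing $d$.
\end{lemma}

\begin{proof}
Let $B$ determine the members of $\Sigma$, with supports in a simple normal crossings divisor. Put
$$P=\max(\log|a_m|-M,0),\qquad Q=\max(M-\log|a_m|,0),$$
and work on a model over $B$ which determines them. They have disjoint supports, and $N_m=M+P=Q+\log|a_m|$. Call a curve $E$ \emph{special} if $\psi(E)>0$ and $E$ meets $\Supp P$ without being contained in it.

If $E\subseteq\Supp P$, then $N_m\cdot E=0$. If $E$ is disjoint from $\Supp P$, then $N_m\cdot E=M\cdot E$. Since $M$ and $N_m$ are nef, we obtain
\begin{align*}
\sum_{E\text{ special}}\psi(E)\,(P\cdot E)&\ge N_m\cdot\psi-M\cdot\psi=d^mD\cdot\psi+O(1),\\
\sum_{E\text{ special}}\Delta(E)\,(P\cdot E)&\le N_m\cdot\Delta=O(d^m).
\end{align*}
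So for large $m$ some special $E$ satisfies $\Delta(E)\le C\psi(E)$.

Let $z_0\in E\cap\Supp P$. The image of $z_0$ in $B$ lies in $\Supp M$, so near it we have $M=\log|u|$ for one of the roots $u$ of $f$. On $E$, the function $X=a_m/u$ has a pole at $z_0$, while the functions $r_i=x_i/u$ are regular there. Hence $X\ne r_i$ on $E$ for each $i$. From
\begin{equation}\label{product}
a_{m+1}=u^d\prod_i(a_m/u-x_i/u)
\end{equation}
we get $\log|a_{m+1}|=dM>M$ at $E$, which completes (i).

For each component of $M_B$, the equality in (i) holds for at most one $m$. So for large $m$ the curve $E$ is contracted in $B$. Thus $E\cong\bP^1$, and the $r_i$ are constant on $E$; among them are $0$ and $1$. Let $B'$ be obtained from $B$ by blowing up the successive centers of $\ord_E$ until $E$ appears. Then (ii) holds at all but at most two points of $E$.

Write $X=W^{p^h}$, where $W\in k(E)$ is separating of degree $\delta$. By the Riemann--Hurwitz formula, $W^{-1}\{0,1,\infty\}$ has at least $\delta+2$ points, and their multiplicities add up to $3\delta$. Hence one of them, $z$, satisfies (ii) and has multiplicity at most $3$. For large $j$, equation \eqref{product} gives
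$$-w_j(a_{m+1})=jdM(E)+\sigma,\qquad \sigma=-\sum_i\ord_z(X-r_i).$$
This exceeds $M(w_j)=jM(E)$, so it equals $d^{m+1}D(w_j)$. Up to sign, $\sigma$ is the multiplicity of $X$ at $z$ times an integer between $1$ and $d$. This proves (iii).

For the last assertion take $\psi=M$. If $D$ were Cartier we could include it in $\Sigma$, and (ii) would give $\sigma=0$. Finally,
\begin{equation}\label{sigma}
\sigma/d^{m+1}=(j+1)D(w_j)-jD(w_{j+1}),
\end{equation}
which gives the claim on denominators.
\end{proof}

We next compare two orbits near infinity, for any $n$. Let $(f,a)$ and $(g,b)$ be pairs whose points are not preperiodic and whose degrees have a common power, and put $\Delta=M_a+M_b$. We replace $f$ and $g$ by iterates of the same degree $d$, keeping $\Delta$, $D_a$ and $D_b$ unchanged. Let $q$ be the largest power of $p$ dividing $d$; thus $q<d$. Put
$$\Theta^a_m=\max(\log|a_m|-\Delta,0)=\max(d^mD_a-\Delta,0),$$
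define $\Theta^b_m$ likewise, and let $\Theta_m=\min(\Theta^a_m,\Theta^b_m)$. These b-divisors are Cartier, $\Theta^a_m+\Delta$ is nef, and $\Theta_{m+1}\ge d\Theta_m$. Given coprime positive integers $r,s$ and $\zeta\in k^\times$, set
$$\rho_m=a_m^r/b_m^s,\qquad \eta_m=\rho_m/\zeta^{d^m}-1.$$
By \eqref{escape}, we have
\begin{equation}\label{recursion}
1+\eta_{m+1}=(1+\eta_m)^d(1+\varepsilon_m),\quad\text{with } w(\varepsilon_m)\ge\Theta_m(w)\text{ if }\Theta_m(w)>0.
\end{equation}

\begin{lemma}\label{lem:exact}
Let $w\in\cV$ satisfy $rD_a(w)=sD_b(w)>0$. Exactly one of the following holds.
\begin{enumerate}
\item[(1)] There is $\gamma(w)\in\bZ[1/p]$ with $w(\eta_m)=\gamma(w)q^m\ge0$ for all large $m$.
\item[(2)] We have $w(\eta_m)>0$ for large $m$, and $w(\eta_m)\ge\Theta_m(w)/q$ for every $m$ such that $w(\eta_m)>0$.
\end{enumerate}
In the second case we say that $w$ is \emph{exact}, and we put $\gamma(w)=\infty$. If the pairs are related, and $w(\eta_m)$ and $\Theta_m(w)$ are both positive for some $m$, then $w$ is exact.
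\end{lemma}

\begin{proof}
Consider the $m$ with $\Theta_m(w)>0$. For these $w(\eta_m)\ge0$, and once $w(\eta_m)$ is positive it remains so. If it is positive, then $(1+\eta_m)^d-1$ has valuation $qw(\eta_m)$. So if $0<qw(\eta_m)<\Theta_m(w)$, then \eqref{recursion} gives $w(\eta_{m+1})=qw(\eta_m)$, and the same inequalities hold for $m+1$. This proves the dichotomy.

Now let the pairs be related, and extend $w$ to $\Fbar$. We may compose $A_1$ and $A_2$ with iterates, replace $h$ by an iterate, and make $h$ monic. Then along an arithmetic progression of indices $m$ we have $a_m=A_1(c_m)$ and $b_m=A_2(c_m)$, with $c_m$ in the orbit of $c$. By \eqref{related}, the leading coefficients of $A_1$ and $A_2$ are roots of unity. Also $-w(c_m)\gg d^m$ and $r\deg A_1=s\deg A_2$. Hence $w(\rho_m-\alpha)\gg d^m$ along the progression, for some $\alpha\in k$. As $w(\eta_m)>0$ for large $m$, we must have $\alpha=\zeta^{d^m}$ for the large $m$ in the progression. This excludes (1).
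\end{proof}

\begin{proposition}\label{prop:two}
Let $n=2$. If two pairs $(f,a)$ and $(g,b)$ form a free set over $k$, then $D_a\cdot D_b>0$.
\end{proposition}

\begin{proof}
Both divisors are nonzero, by Benedetto's theorem applied on a generic section. Suppose $D_a\cdot D_b=0$, so that their classes are proportional. We will show that the pairs are related.

If $u$ is $a$, $b$ or a root of $fg$, then $(u)_\infty\le D_a+D_b+M_a+M_b$. Two of these elements, $u$ and $u'$, are algebraically independent, so $(u)_\infty\cdot(u')_\infty>0$. By Lemma~\ref{lem:hodge} and \eqref{square}, they cannot both have zero product with $D_a$. Hence, by symmetry, we may assume $D_a\cdot M_a>0$. Lemmas~\ref{lem:special} and~\ref{lem:rigid} give $D_b=cD_a$ with $c\in\bQ_{>0}$. So $D_b$ is not Cartier. This forces $M_b\neq0$, and then $D_b\cdot M_b>0$ by Lemma~\ref{lem:hodge}. The situation is therefore symmetric.

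\emph{Step 1: the degrees.} Let $d=\deg f$ and $e=\deg g$, and let $\ell\ne p$ be a prime dividing $d$. Apply Lemma~\ref{lem:special} to $(f,a)$ with $\psi=M_a$ and $\Delta=M_b$. Let $m'$ be minimal with $e^{m'}>2Cd^m/c$. For large $j$ we have $e^{m'}D_b(w_j)>M_b(w_j)$, so $e^{m'}D_b(w_j)=-w_j(b_{m'})$ is an integer. By \eqref{sigma}, $ce^{m'}\sigma/d^{m+1}\in\bZ$. Letting $m\to\infty$ we get
$$\frac{\ord_\ell e}{\log e}\ge\frac{\ord_\ell d}{\log d}>0.$$
By symmetry equality holds, so $d$ and $e$ have a common power. We now use the notation introduced before Lemma~\ref{lem:exact}, with $rD_a=sD_b$. We may assume $r\ge s$, so that $\Theta_m=\Theta^a_m$. Write $D=D_a$.

\emph{Step 2: exactness.} Choose $w_0=\ord_{E_0}$ and $m_0$ with $\Theta_{m_0}(w_0)>0$. The function $\rho_{m_0}$ is a unit at every valuation where $\Theta_{m_0}>0$. So on a suitable model it has no zero or pole on the projective curve $E_0$, and it is constant there. We choose $\zeta$ so that this constant is $\zeta^{d^{m_0}}$. Then $\gamma(w_0)>0$. We claim that every $w$ with $D(w)>0$ is exact.

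For rational $\tau>0$ put
$$\Psi_m=\max\bigl(\Theta_m-\tau(d/q)^m(1/\eta_m)_\infty,\ 0\bigr),$$
with $\Psi_m=0$ if $\eta_m=0$. We check that $\Psi_m+\Delta$ is nef, on a model which determines all the terms. Only the curves $E\subseteq\Supp\Psi_m$ need to be considered. Since $\min(\Theta_m,(\eta_m)_\infty)=0$, such a curve satisfies $(1/\eta_m)_\infty\cdot E=(\eta_m)_\infty\cdot E=0$. Also, $\Psi_m$ exceeds the first entry of the maximum by an effective divisor not containing $E$. Hence $(\Psi_m+\Delta)\cdot E\ge(\Theta_m+\Delta)\cdot E\ge0$.

The b-divisors $d^{-m}(\Psi_m+\Delta)$ lie between $0$ and $D+\Delta$. They converge pointwise to a b-divisor $D_\tau$, which equals $\max(D-\tau\gamma,0)$ where $D>0$ and vanishes elsewhere. So $D_\tau$ is nef, has rational values, and satisfies $0\le D_\tau\le D$. By \eqref{square} and Lemma~\ref{lem:rigid}, it is a multiple of $D$. If $\gamma$ were finite somewhere, this multiple would be nonzero for small $\tau$. Then $\gamma$ would be a positive rational multiple of $D$ on $\{D>0\}$. But $\gamma$ has no $\ell$ in its denominators, which contradicts Lemma~\ref{lem:special}. The claim follows.

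\emph{Step 3: an algebraic relation.} If $\zeta$ is a root of unity, we pass to further iterates so that $\zeta^{d^m}$ is eventually constant, and we let $\omega$ be this constant. Otherwise $\omega$ is an indeterminate. Give $x$ weight $s$ and $y$ weight $r$. Let $\rho=x^r/y^s$, and let $t$ be a Laurent monomial of weight $-1$. Every Laurent monomial of weight $-j$ is $t^j$ times a power of $\rho$. Choose $l\ge1$ such that $K=d^l/q$ exceeds $2rsq^l$, and put
$$T=\frac{f^l(x)^r-\omega^{d^l}g^l(y)^s}{y^{sd^l}}\in F[\omega][\rho^{\pm1},t].$$
Then $T\equiv\rho^{d^l}-\omega^{d^l}\pmod t$. So in the local ring of $F(\omega)[\rho^{\pm1},t]$ at $(\rho-\omega,t)$, the ideal $(T,t^K)$ has colength at most $Kq^l$. There are at least $K^2/(2rs)>Kq^l$ monomials in $x,y$ of weight less than $K$. Hence there is a nonzero $Q\in F[\omega][x,y]$ of weight less than $K$ such that
$$G_0\,t^{K-1}Q=G_1T+G_2t^K,$$
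where $G_i\in F[\omega][\rho^{\pm1},t]$ and $G_0$ does not vanish at $(\rho,t)=(\omega,0)$.

Substitute $(\zeta^{d^m},a_m,b_m)$ for $(\omega,x,y)$, and denote the values by a subscript $m$. Fix $w$ with $D(w)>0$ and let $m\to\infty$. We have $w(t_m)=d^mD(w)/s$. By \eqref{escape} and Step~2,
$$w(T_m)=w(\eta_{m+l})\ge Kw(t_m)-O(1).$$
The valuations of $G_{1,m}$ and $G_{2,m}$ are bounded below. That of $G_{0,m}$ is eventually constant: both $w(t_m)$ and $w(\eta_m)$ tend to infinity, and a nonzero element of $F[\omega]$ has the same valuation at all but finitely many points of $k$. Therefore $w(Q_m)\to\infty$.

At the valuations where $D=0$, both $\log|a_m|$ and $\log|b_m|$ are at most $\Delta$. So on a fixed model $B$ with $D_B\ne0$, the poles of $Q_m$ are bounded by a fixed divisor, while its order along each component of $D_B$ tends to infinity. Thus $Q(\zeta^{d^m},a_m,b_m)=0$ for all large $m$.

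\emph{Step 4: conclusion.} We work over $\Fbar$ and make two remarks. First, suppose an irreducible affine curve has a finite endomorphism whose degree is not a power of $p$. The separable part of this map has degree at least $2$ and is totally ramified over the places at infinity. By the Riemann--Hurwitz formula, the normalization of the curve is $\bA^1$ or $\bG_m$.

Second, the case of $\bG_m$ cannot occur if a nonconstant regular function $A$ semiconjugates the endomorphism to an iterate of $f$. Otherwise, after iterating and rescaling, $f^j(A(z))=A(z^{d^j})$ for a Laurent polynomial $A$. Since $A$ omits at most one value, $a_m=A(z)$ for some $m$ and some $z\in\Fbar^\times$. Then $d^mD(w)$ is an integer multiple of $w(z)$, for any extension of $w$. So $D$ has bounded denominators, contrary to Lemma~\ref{lem:special}. The same remark applies to $g$.

We claim that the points $(a_m,b_m)$ are not Zariski dense in $\bA^2$. This is clear from Step~3 if $\zeta$ is a root of unity. If it is not, and the points are dense, then the closure of $\{(\zeta^{d^m},a_m,b_m)\}$ in $\bG_m\times\bA^2$ has a component $S$ which is a surface, dominates $\bA^2$, and is periodic under $(\omega,x,y)\mapsto(\omega^d,f(x),g(y))$. The function $\omega$ is nonconstant on $S$, so it is not algebraic over both $\Fbar(x)$ and $\Fbar(y)$; say it is not algebraic over $\Fbar(y)$. For all but finitely many $y_0$, the fiber $S\cap\{y=y_0\}$ is then a curve on each component of which $\omega$ and $x$ are nonconstant. A polynomial of degree at least $2$ has infinitely many periodic points \cite[Theorem~5.1]{Fak}, so we may take $y_0$ periodic. Then some component of the fiber is periodic. It carries the nonconstant unit $\omega$, which contradicts our two remarks.

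Hence infinitely many $(a_m,b_m)$ lie on an irreducible curve which is periodic for $(f,g)$. Both coordinates are nonconstant on it, and by our remarks its normalization is $\bA^1$. The two coordinates and the induced endomorphism are the polynomials $A_1$, $A_2$ and $h$ of \eqref{related}. This contradicts freeness.
\end{proof}

The next proposition is the key step in passing to higher dimension.

\begin{proposition}\label{prop:three}
Let $n=2$, and let $(f,a)$, $(g,b)$ and $(f',a')$ be pairs, the last with b-divisors $M'$ and $D'$. Assume that $D_a\cdot D'>0$, that $D_b\cdot D'>0$, and that for some $m_1$,
\begin{equation}\label{overlap}
D'\cdot\min\bigl(M',\ \max(\log|a_{m_1}|-M_a-M_b,0)\bigr)>0.
\end{equation}
If a model contains infinitely many curves $Y_j$ on which $a'$ is preperiodic and the first two pairs are related, then $D_a\cdot D_b=0$.
\end{proposition}

\begin{proof}
The degrees of $f$ and $g$ have a common power, so we may use the notation introduced before Lemma~\ref{lem:exact}. Since $\Theta^a_m$ increases with $m$, we still have $D'\cdot\min(M',\Theta^a_{m_1})>0$ after passing to iterates.

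On $Y_j$ we have $D_b|_{Y_j}=\kappa_jD_a|_{Y_j}$, and by Lemma~\ref{lem:equi} the numbers $\kappa_j$ have a positive limit. So there is $m_0$ such that $\Theta_{m_0}\ge\Theta^a_{m_1}$ at all places of $Y_j$, for all large $j$. Lemma~\ref{lem:equi} now shows that $\psi=\min(M',\Theta_{m_0})$ satisfies $D'\cdot\psi>0$.

Apply Lemma~\ref{lem:special} to $(f',a')$ and $\psi$, including $\Theta_{m_0}$, $\dv a_{m_0}$ and $\dv b_{m_0}$ in $\Sigma$, and fix one of the resulting triples $(B',E,z)$. We have
$$\mu:=D'\cdot\dv\fm_z>0.$$
Indeed, if $\mu=0$, then on every higher model $D'$ has degree zero on each curve over $z$. So $D'$ agrees over $z$ with the pullback of $D'_{B'}$, which is a multiple of $E$ near $z$ by (ii). This contradicts (iii).

Choose $r,s$ with $rD_a(E)=sD_b(E)$. Then $\rho_{m_0}$ is a unit at $z$, and we choose $\zeta$ with $\rho_{m_0}(z)=\zeta^{d^{m_0}}$. For $m\ge m_0$, the function $\varepsilon_m$ of \eqref{recursion} has positive value at all valuations centered at $z$. So $\varepsilon_m\in\fm_z$, and hence $\eta_m\in\fm_z$.

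\emph{Step 1: the valuation $\ord_z$ is exact.} Here $\ord_z$ is the multiplicity at $z$. Fix $m>m_0$ and put $K=d^{m-m_0}/q$. Let $j$ be large, and let $v$ be a place of $Y_j$ centered at $z$. The pairs are related on $Y_j$, so $v$ is exact by Lemma~\ref{lem:exact}, and
$$v(\eta_m)\ge\Theta_m(v)/q\ge K\,\Theta_{m_0}(v)\ge K\,v(\fm_z).$$
This bound does not depend on the relation which holds on $Y_j$. It shows that the ideal $\fa=(\eta_m)+\fm_z^K$ satisfies $\dv\fa\cdot Y_j=K\dv\fm_z\cdot Y_j$. By Lemma~\ref{lem:equi}, $D'\cdot\dv\fa=K\mu$.

On a model over $B'$ which determines $\dv\fa$, write $D'$ as the pullback of $D'_{B'}$ minus an exceptional divisor $X$. Since $D'$ is nef, $-X^2\le(D'_{B'})^2$. The Cauchy--Schwarz inequality for exceptional divisors gives
$$K^2\mu^2=(X\cdot\dv\fa)^2\le(D'_{B'})^2\,e(\fa)\le(D'_{B'})^2\,K\ord_z(\eta_m).$$
The last inequality holds because $\fa$ contains $\eta_m$ and the $K$-th power of a general element of $\fm_z$. Thus $\ord_z(\eta_m)\gg d^m$, and $\ord_z$ is exact.

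\emph{Step 2: exactness spreads.} Fix $m\ge m_0$. Take a model on which $\ord_z$ is given by a curve, which determines $\Theta_m$, $\Theta^a_m$, $\Theta^b_m$, $\Delta$ and $(\rho_m)_\infty$, and on which $\Supp\Theta_m$ has simple normal crossings. Let $\cC$ be the connected component of $\Supp\Theta_m$ containing that curve. We claim that all the curves in $\cC$ are exact, and that $\rho_m$ is a unit at each point of $\cC$.

Let $E_1\subseteq\cC$ be exact and let $x\in E_1$. As before, $\varepsilon_l\in\fm_x$ for $l\ge m$. The morphism $\rho_m$ is a nonzero constant on $E_1$, so $\rho_l$ is a unit at $x$ for all $l\ge m$. If another curve $E_2$ of $\cC$ passes through $x$, it follows that $rD_a(E_2)=sD_b(E_2)$.

Suppose $E_2$ is not exact, and put $\gamma=\gamma(E_2)$. Let $\xi$ be a local equation of $E_2$, and for large $l$ let $\lambda_l\ne0$ be the restriction of $\eta_l/\xi^{\gamma q^l}$ to $E_2$. By \eqref{recursion}, for large $l$ we have $\lambda_{l+1}=(d/q)\lambda_l^q$ if $\gamma>0$, and $1+\lambda_{l+1}=(1+\lambda_l)^d$ if $\gamma=0$. In both cases $\lambda_l$ vanishes at $x$ to order $O(q^l)$. But this order is at least $\ord_{E_1}(\eta_l)\gg d^l$. The contradiction proves the claim.

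\emph{Step 3: conclusion.} The rest of the argument is symmetric in $a$ and $b$, so assume $r\ge s$. At all valuations centered on $\cC$ we have $rD_a=sD_b$, and hence $\Theta_m=\Theta^a_m$ near $\cC$. Let $\Theta_m^{\cC}$ be the part of $\Theta_m$ supported on $\cC$. Since $\Theta^a_m+\Delta$ is nef, so is $\Theta^{\cC}_m+\Delta$.

Let $D''$ be the pointwise limit of $d^{-m}(\Theta^{\cC}_m+\Delta)$ along a nonprincipal ultrafilter. It is nef, it is positive at $\ord_z$, and $0\le D''\le\min(D_a,D_b)$. By \eqref{square}, $D''\cdot D_a=D''\cdot D_b=0$. Lemma~\ref{lem:hodge} then gives $D_a\cdot D_b=0$.
\end{proof}

We can now prove our main technical result.

\begin{proposition}\label{prop:main}
Let $(f_i,a_i)_{i\in I}$ be pairs over $F$. If $I$ is free over $k$, then $H^{n-|I|}\cdot\prod_{i\in I}D_i>0$.
\end{proposition}

\begin{proof}
We use induction on $|I|$, for all $k$ and $F$ at once. Passing to a generic section, we may assume $I=\{1,\dots,n\}$. The case $n=1$ is Benedetto's theorem, and the case $n=2$ is Proposition~\ref{prop:two}. Let $n\ge3$.

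Suppose first that $\td_k(J)=|J|=j$ for some $J$ with $0<j<n$, and let $u_1,\dots,u_j$ be a transcendence basis of $kF_J$. The set $I\setminus J$ is free over the algebraic closure of $kF_J$. By induction, $R=\prod_{i\notin J}D_i$ satisfies $R\cdot(u_1)_\infty\cdots(u_j)_\infty>0$. Also by induction, Lemma~\ref{lem:big} applies to $L=\sum_{i\in J}D_i$ over $kF_J$. So $L\ge\epsilon\sum_l(u_l)_\infty$ up to $\bQ$-linear equivalence, for some $\epsilon>0$, and this inequality pulls back to $F$. Hence $L^j\cdot R>0$. By \eqref{square}, this number is $j!\,D_1\cdots D_n$.

We may therefore assume that
\begin{equation}\label{strict}
\td_k(J)\ge|J|+1\quad\text{whenever }\emptyset\ne J\subsetneq I.
\end{equation}
Suppose that $D_1\cdots D_n=0$. Put $R=D_2\cdots D_{n-1}$ and consider the form $(\psi,\psi')\mapsto\psi\cdot\psi'\cdot R$. By induction, $H$ pairs positively with $H$, $D_1$ and $D_n$. Choose $c>0$ so that $D_1-cD_n$ is orthogonal to $H$. This vector is isotropic by \eqref{square}, so the Hodge index theorem gives
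$$\psi\cdot D_1\cdot R=c\,\psi\cdot D_n\cdot R\quad\text{for every Cartier b-divisor }\psi.$$

By Lemma~\ref{lem:infinite}, a fixed model has infinitely many prime divisors $Y$ on which $a_n$ is preperiodic. Discarding finitely many, we may assume that all the pairs restrict to $Y$, and that $Y$ meets an open set on which the maps to models of the fields $kF_J$ are flat. Then each $\td_k(J)$ drops by at most one on $Y$. By \eqref{strict}, the first $n-1$ pairs satisfy condition (c) on $Y$. On the other hand, Lemma~\ref{lem:restrict} gives
$$D_1|_Y\cdots D_{n-1}|_Y=c\,D_2|_Y\cdots D_n|_Y=0.$$
By induction, (a) or (b) fails on $Y$. After renumbering, either $a_1$ is preperiodic on infinitely many of the $Y$, or the first two pairs are related on infinitely many of them.

On any generic section of dimension two, Proposition~\ref{prop:two} gives $D_i\cdot D_j>0$ for $i\ne j$. In the first alternative, Lemma~\ref{lem:equi} would make the classes of $D_1$ and $D_n$ proportional there, which is impossible. To exclude the second alternative, we find a section on which \eqref{overlap} holds.

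By \eqref{strict}, $f_n$ has a root $u\notin k$, and $\{1,n\}$ is free over the algebraic closure of $k(u)$. By induction, and since $(u)_\infty\le M_n$,
$$D_1\cdot M_n\cdot D_n\cdot H^{n-3}>0.$$
Let $\Theta=\max(\log|f_1^m(a_1)|-M_1-M_2,0)$. As $\Theta\ge d_1^mD_1-M_1-M_2$, we may fix $m$ so large that
\begin{equation}\label{positive}
\Theta\cdot M_n\cdot D_n\cdot H^{n-3}>0.
\end{equation}
Put $\psi=\min(\Theta,M_n)$, and let $H'$ be very ample on a model $B$ which determines $H$, $\Theta$, $M_n$ and $\psi$. Suppose $\psi\cdot D_n\cdot H'^{\,n-2}=0$. Then $\psi\cdot D_n$ has zero product with any $n-2$ ample classes on $B$, and hence with any $n-2$ Cartier classes on $B$. But
$$\Theta\cdot M_n=(\Theta-\psi)\cdot(M_n-\psi)+\psi\cdot(\Theta+M_n-\psi),$$
and $\Theta-\psi$ and $M_n-\psi$ have disjoint supports. This contradicts \eqref{positive}.

So on the generic section of dimension two defined by $H'$, the pairs numbered $1$, $2$ and $n$ satisfy the hypotheses of Proposition~\ref{prop:three}. It gives $D_1\cdot D_2=0$ there, which is the desired contradiction.
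\end{proof}

A hyperplane section is bounded above by a sum of b-divisors $(u)_\infty$. So Proposition~\ref{prop:main} shows that, if $J$ is free over $k$, there are $u_1,\dots,u_{n-|J|}\in F$ such that
\begin{equation}\label{L}
L=\sum_{i\in J}D_i+\sum_{j=1}^{n-|J|}(u_j)_\infty\quad\text{satisfies}\quad L^n>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main}]
After replacing $V$ by a generically finite cover, we may assume that the pairs are normalized and that the roots lie in $\Omega(V)$.

Assume that the set in the theorem is dense, and let $J$ be free over $\Fpbar$. As subsets of free sets are free, it suffices to show that $N=\td_\Omega(J)$ is at least $|J|$. Suppose it is not. Let $V'$ be an affine variety with function field $\Omega F_J$. The parameters at which all $a_i$ with $i\in J$ are preperiodic are dense in $V'$. Descend $V'$ and these pairs to a finitely generated extension $K_0$ of $\Fpbar$, of transcendence degree $\tau$. The set of such parameters is a union of subvarieties defined over $K_0$, so its points algebraic over $K_0$ are still dense.

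Now take $k=\Fpbar$ and $F=K_0(V')$. Then $n=N+\tau\ge|J|$, so $\tau\ge1$. Our parameters give a Zariski dense family of subvarieties $Y$ of dimension $\tau$ in a model of $F$, with $D_i|_Y=0$ for $i\in J$. For $L$ as in \eqref{L}, the restriction $L|_Y$ is a sum of $n-|J|<\tau$ terms $(u_j)_\infty$. Hence $(L|_Y)^\tau=0$, contrary to Lemma~\ref{lem:big}.

Conversely, assume the condition of the theorem. Let $J\subseteq I$ be maximal among the sets which are free over $\Fpbar$; it is then free over $\Omega$. Take $k=\Omega$ and $F=\Omega(V)$, and denote the $n$ terms of \eqref{L} by $L_1,\dots,L_n$. Let $U$ be any dense open subset of the set given by Lemma~\ref{lem:big}. We construct subvarieties $Y_0\supset Y_1\supset\dots\supset Y_n$ meeting $U$, where $Y_j$ has codimension $j$ and $L_1,\dots,L_j$ vanish on $Y_j$.

Given $Y_j$ with $j<n$, Lemma~\ref{lem:big} and \eqref{square} show that $L_{j+1}|_{Y_j}\ne0$. If $L_{j+1}=(u)_\infty$, we take for $Y_{j+1}$ a component of a general fiber of $u$ on $Y_j$. If $L_{j+1}=D_i$, Lemma~\ref{lem:infinite} provides a $Y_{j+1}$ on which $a_i$ is preperiodic. At the point $Y_n\in U$, all the $a_i$ with $i\in J$ are preperiodic. So the set $\mathcal P$ of such parameters is dense.

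It remains to show that each $a_i$ with $i\notin J$ is preperiodic at all points of $\mathcal P$ in some dense open set. This is clear if $a_i$ is preperiodic, or if its pair is related to one indexed by $J$. Otherwise, by maximality, there is $J'\subseteq J$ such that $F'=\Fpbar F_{J'\cup\{i\}}$ has transcendence degree $|J'|$ over $\Fpbar$. Apply Proposition~\ref{prop:main} and Lemma~\ref{lem:big} to $J'$ and $F'/\Fpbar$. We obtain an open set $U'$ in a model of $F'$ which meets no subvariety of positive dimension on which all the points indexed by $J'$ are preperiodic. A dense open subset of $V$ maps to $U'$, and the points of $\mathcal P$ in it must map to closed points. At such a parameter the $i$-th pair is defined over $\Fpbar$, so its point is preperiodic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{uniform}]
Normalize $f$ and $g$. The roots of $f$, the roots of $g$ and the curve $Z$ are parametrized by a scheme of finite type over $k=\Fpbar$, whose $k$-points satisfy the conclusion. By Noetherian induction, it suffices to find a bound on a dense open subset of each irreducible subvariety $T$ of dimension $t\ge1$. If the generic curve over $T$ is preperiodic for some $(f^m,g^n)$, the same holds on an open set. So assume that it is not.

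Let $B$ be the $t$-th fiber power of the curve over $T$, with coordinates $(x_j,y_j)$ for $1\le j\le t$. It has dimension $2t$, and we claim that the $2t$ pairs $(f,x_j)$ and $(g,y_j)$ form a free set over $k$. Condition (a) is clear. Pairs with different indices are unrelated, because their points are algebraically independent over $k(T)$. A relation between $(f,x_j)$ and $(g,y_j)$ would make the generic curve preperiodic.

For (c), take a subset which contains both pairs for $\alpha$ indices and exactly one pair for $\beta$ indices. Adjoining a point $(x_j,y_j)$ raises the transcendence degree by $2$, unless $Z$ is already defined over the algebraic closure of the field obtained so far. So the total is at least $\min(2\alpha,t+\alpha)+\beta=2\alpha+\beta$, which proves the claim.

By Proposition~\ref{prop:main} and Lemma~\ref{lem:big}, a proper closed set $W\subset B$ contains every subvariety of positive dimension on which all $2t$ points are preperiodic. Consider a point of $T$, with values in an algebraically closed field, which is not defined over $k$. Let $P$ be the set of preperiodic points on the corresponding curve $Z$. The closure in $B$ of each point of $P^t$ has positive dimension, so $P^t\subseteq W$. Over a dense open subset of $T$, the set $W$ cuts out a proper closed subset of $Z^t$ of bounded degree. This bounds $|P|$.
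\end{proof}

\begin{thebibliography}{DGH21}

\bibitem[AG25]{AG}
S.~Asgarli and D.~Ghioca, \emph{Collision of orbits for families of polynomials defined over fields of positive characteristic}, arXiv:2508.06279.

\bibitem[BD11]{BD11}
M.~Baker and L.~DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. \textbf{159} (2011), 1--29.

\bibitem[BD13]{BD13}
M.~Baker and L.~DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi \textbf{1} (2013), e3.

\bibitem[Ben05]{Ben}
R.~L.~Benedetto, \emph{Heights and preperiodic points of polynomials over function fields}, Int. Math. Res. Not. (2005), no.~62, 3855--3866.

\bibitem[BFJ08]{BFJ}
S.~Boucksom, C.~Favre and M.~Jonsson, \emph{Degree growth of meromorphic surface maps}, Duke Math. J. \textbf{141} (2008), 519--538.

\bibitem[CLT09]{CLT}
A.~Chambert-Loir and A.~Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier \textbf{59} (2009), 977--1014.

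\bibitem[DAO26]{DAO}
\emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[DM24]{DM}
L.~DeMarco and N.~M.~Mavraki, \emph{The geometry of preperiodic points in families of maps on $\bP^N$}, preprint, 2024.

\bibitem[DM26]{DM2}
L.~DeMarco and N.~M.~Mavraki, \emph{Dynamical relations on $\bP^1$, higher bifurcations, and arithmetic bigness}, arXiv:2610.40147.

\bibitem[DGH21]{DGH}
V.~Dimitrov, Z.~Gao and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. (2) \textbf{194} (2021), 237--298.

\bibitem[Fak03]{Fak}
N.~Fakhruddin, \emph{Questions on self maps of algebraic varieties}, J. Ramanujan Math. Soc. \textbf{18} (2003), 109--122.

\bibitem[FG22]{FG}
C.~Favre and T.~Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Annals of Mathematics Studies, vol.~214, Princeton University Press, 2022.

\bibitem[Ghi24]{Gh}
D.~Ghioca, \emph{Simultaneously preperiodic points for a family of polynomials in positive characteristic}, arXiv:2402.16179.

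\bibitem[GHN16]{GHN}
D.~Ghioca, L.-C.~Hsia and K.~D.~Nguyen, \emph{Simultaneously preperiodic points for families of polynomials in normal form}, arXiv:1610.09422.

\bibitem[GHT13]{GHT}
D.~Ghioca, L.-C.~Hsia and T.~J.~Tucker, \emph{Preperiodic points for families of polynomials}, Algebra Number Theory \textbf{7} (2013), 701--732.

\bibitem[GY26]{GY}
C.~Gong and J.~W.~Yap, \emph{Non-Archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.

\bibitem[JY26]{JY}
Z.~Ji and J.~W.~Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\bP^1)^n$}, arXiv:2610.40152.

\bibitem[Laz04]{Laz}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer-Verlag, Berlin, 2004.

\bibitem[LN25]{LN1}
J.~Lee and G.~Nam, \emph{On simultaneously preperiodic points for one-parameter families of polynomials in characteristic $p$}, arXiv:2509.15079.

\bibitem[LN26]{LN2}
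J.~Lee and G.~Nam, \emph{Simultaneously preperiodic points and colliding orbits for families of polynomials in characteristic $p$}, arXiv:2610.17650.

\bibitem[MZ10]{MZ}
D.~Masser and U.~Zannier, \emph{Torsion anomalous points and families of elliptic curves}, Amer. J. Math. \textbf{132} (2010), 1677--1691.

\bibitem[YZ17]{YZ1}
X.~Yuan and S.-W.~Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\bibitem[YZ21]{YZ2}
X.~Yuan and S.-W.~Zhang, \emph{Adelic line bundles on quasi-projective varieties}, arXiv:2105.13587.

\end{thebibliography}
\end{document}
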